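\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Edge-colourings of hypergraphs with bounded intersections]{Edge-colourings of hypergraphs with bounded intersections: a proof of the Alon--Kim conjecture}
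\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hypergraph is $t$-simple if no two of its edges share more than $t$ vertices. For all fixed $k\ge t\ge 1$, we show that every $k$-uniform $t$-simple hypergraph of maximum degree at most $D$ has chromatic index at most $(t-1+1/t+o(1))D$. This proves a conjecture of Alon and Kim from 1997, and the constant is best possible whenever a projective plane of order $t-1$ exists. Moreover, it suffices to assume that every set of $t+1$ vertices lies in $o(D)$ edges. The result thus extends the Pippenger--Spencer theorem and gives an asymptotic version of Shannon's theorem for hypergraphs. The main step is a `local' form of the F\"uredi--Kahn--Seymour theorem on fractional matchings, which we obtain from a random vortex.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{hypergraph} $\cH$ consists of a finite set $V(\cH)$ of \emph{vertices} and a finite multiset of non-empty subsets of $V(\cH)$, called \emph{edges}. We identify $\cH$ with its multiset of edges. It is \emph{$k$-uniform} if all edges have size $k$, and \emph{$k$-bounded} if all edges have size at most $k$. The \emph{degree} $d_\cH(X)$ of a vertex set $X$ is the number of edges containing $X$. We write $\Delta_j(\cH)$ for the largest degree of a set of $j$ vertices, and $\Delta(\cH)\coloneqq\Delta_1(\cH)$. The \emph{chromatic index} $\chi'(\cH)$ is the least number of matchings (sets of pairwise disjoint edges) into which $\cH$ can be partitioned.

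Graphs of maximum degree $D$ have chromatic index at most $D+1$ by Vizing's theorem~\cite{Vizing}. If parallel edges are allowed, then the optimal bound is $\lfloor 3D/2\rfloor$, by Shannon's theorem~\cite{Shannon}. For $k$-bounded hypergraphs, the greedy algorithm uses at most $k(D-1)+1$ colours. In this paper we determine asymptotically how much can be saved when the intersections of edges are bounded, up to the existence of projective planes.

\subsection{Hypergraphs of small codegree}

Pippenger and Spencer~\cite{PS} proved that a $k$-uniform hypergraph with $\Delta(\cH)\le D$ and $\Delta_2(\cH)=o(D)$ has chromatic index at most $(1+o(1))D$. Kahn~\cite{KahnList} extended this to list colouring, and Molloy and Reed~\cite{MR} sharpened the error term.

Much less is known when pairs of vertices may have degree comparable to $D$. For multigraphs, Kahn~\cite{KahnMulti} showed that the chromatic index is asymptotic to its fractional relaxation. Kahn and Kayll~\cite{KK} obtained near-optimal edge covers in hypergraphs in which only the triples are required to have small degree. Both proofs use special properties of random matchings in \emph{graphs}. See~\cite{survey} for a survey of the area.

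\subsection{The Alon--Kim conjecture}

A hypergraph is \emph{$t$-simple} if any two edges have at most $t$ vertices in common. Throughout the paper, let
\[
\rho_t\coloneqq t-1+\frac1t .
\]
Take a projective plane of order $t-1$ (a triangle if $t=2$), replace each line by $D/t$ copies, and add $k-t$ new vertices to each copy. The resulting hypergraph is $k$-uniform and $t$-simple, has maximum degree $D$, and consists of $\rho_tD$ pairwise intersecting edges. Alon and Kim conjectured that asymptotically nothing worse can happen.

\begin{conjecture}[Alon and Kim~\cite{AK}]\label{conj:AK}
For all integers $k\ge t\ge1$ and every $\eps>0$, if $D$ is sufficiently large, then every $k$-uniform $t$-simple hypergraph $\cH$ with $\Delta(\cH)\le D$ satisfies $\chi'(\cH)\le(\rho_t+\eps)D$.
\end{conjecture}

Alon and Kim proved this for intersecting hypergraphs. The case $t=1$ follows from the Pippenger--Spencer theorem and the case $k=t=2$ from Shannon's theorem. Recently, Frederickson, Hao, and Kelly~\cite{FHK} obtained improved upper bounds by a nibble argument. To our knowledge, the conjecture has remained open for all $k\ge3$ and $t\ge2$. Our main result proves it under a weaker hypothesis.

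\begin{theorem}\label{thm:main}
For all integers $k\ge t\ge1$ and every $\eps>0$, there exist $\delta>0$ and $D_0$ such that the following holds for all $D\ge D_0$. If $\cH$ is a $k$-bounded hypergraph with $\Delta(\cH)\le D$ and $\Delta_{t+1}(\cH)\le\delta D$, then
\[
\chi'(\cH)\le\Big(t-1+\frac1t+\eps\Big)D .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
The following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item Conjecture~\ref{conj:AK} is true.
\item For fixed $k$, every $k$-bounded hypergraph of maximum degree at most $D$ has chromatic index at most $(k-1+1/k+o(1))D$ as $D\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
A $t$-simple hypergraph satisfies $\Delta_{t+1}\le1$, which gives (i). A $k$-bounded hypergraph satisfies $\Delta_{k+1}=0$, which gives (ii).
\end{proof}

\subsection{Fractional matchings and local distributions}

A \emph{fractional matching} of a hypergraph $\cP$ is a function $x\colon\cP\to[0,1]$ with $\sum_{p\ni v}x_p\le1$ for every vertex $v$. Extending a result of F\"uredi~\cite{Furedi}, F\"uredi, Kahn, and Seymour~\cite{FKS} proved that if $\cP$ is $t$-uniform, then there is a random matching $M$ with $\PP[p\in M]\ge x_p/\rho_t$ for all $p\in\cP$. This is the fractional version of Corollary~\ref{cor:main}(ii).

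Their theorem gives no control over correlations. Since the number of vertices in Conjecture~\ref{conj:AK} is not bounded in terms of $D$, we cannot use a union bound. We need random matchings in which distant edges appear independently, and we cannot afford to lose a constant factor in the probabilities.

\begin{definition}[Locality]
A family of random variables $(Z_e)_{e\in\cH}$ is \emph{$R$-local in $\cH$} if there are independent random variables $(\omega_v)_{v\in V(\cH)}$, called \emph{labels}, such that each $Z_e$ is determined by the labels of the vertices at distance at most $R$ from $e$. A random matching $M$ is \emph{$R$-local} if $(\one[e\in M])_{e\in\cH}$ is $R$-local.
\end{definition}

\begin{theorem}\label{thm:local}
For all $t,d\in\mathbb N$ and $\delta\in(0,1)$, there exist $R,S\in\mathbb N$ such that the following holds. Let $\cP$ be a $t$-bounded hypergraph with $\Delta(\cP)\le d$, and let $x$ be a fractional matching of $\cP$. Then there are $R$-local random matchings $M_1,\dots,M_S$ of $\cP$ such that every $p\in\cP$ satisfies
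\[
\PP[p\in M_s]\ge \frac{x_p}{\rho_t}-\delta
\]
for all but at most $\delta S$ indices $s\in[S]$.
\end{theorem}

\begin{remark}
We do not prove the list version of Conjecture~\ref{conj:AK}, and we make no attempt to estimate the error term in Theorem~\ref{thm:main}.
\end{remark}

\subsection{Notation}

Let $[n]\coloneqq\{1,\dots,n\}$ and $a_+\coloneqq\max\{a,0\}$. Two edges \emph{meet} if they intersect, so every edge meets itself. Distances in a hypergraph are measured in the graph which joins two vertices when they lie in a common edge. The distance between two vertex sets is the least distance between their members, and it is infinite if one of them is empty. The \emph{components} of a set of edges are the classes of the transitive closure of the relation of meeting. We write $\|\cdot\|$ for the Euclidean norm. Constants in a hierarchy such as $a\ll b,c$ are chosen from right to left, with $a>0$ sufficiently small in terms of $b$ and $c$.

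\subsection{Proof outline}

Our scheme has parallels in the work of Kang, Kelly, K\"uhn, Osthus, and Pfenninger~\cite{KKKOP} on Dirac hypergraphs, who upgraded existence theorems for matchings to well-spread distributions. They combined two ideas. The first is to find a matching in a reduced hypergraph and to complete the work inside pseudorandom pieces. The second is to build the matching level by level along a random \emph{vortex}. One has no control over the last level, but any given edge is unlikely to land there. Both ideas have analogues here. As our hypergraphs are sparse, the vortex and the reduced hypergraph are constructed differently.

We prove Theorem~\ref{thm:local} in Section~\ref{sec:vortex}. We let $x$ perform a random walk which almost preserves the total weight at every vertex. Whenever a vertex lies in at most $t$ live edges, these edges are frozen, and the edges frozen in one step form a level of the vortex. Walks of this kind come from discrepancy theory~\cite{BF,LM}. We replace the usual projection onto the kernel by a polynomial in the incidence matrix, which makes the walk local. We discard the edges that are still live at the end and colour the levels greedily in reverse order. The inequality that produces $\rho_t$ here is the one used by Chan and Lau~\cite{CL} in their algorithmic proof of the F\"uredi--Kahn--Seymour theorem.

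This shows only that an \emph{average} edge is unlikely to be discarded. To obtain the same for \emph{every} edge, we show that it holds on average with respect to arbitrary weights, using the shifting technique of~\cite{HM,Baker}. The usual next step would be the minimax theorem, but a mixture of local distributions need not be local. Instead we make the construction depend continuously on the weights and apply Brouwer's fixed point theorem, as in the standard existence proof for market equilibria~\cite{Gale}.

In Sections~\ref{sec:main} and~\ref{sec:packets} we deduce Theorem~\ref{thm:main}. The pairs of large degree split the edges of $\cH$ into pieces, and the pieces of size at most $t$ form a reduced hypergraph of bounded degree. (For $t=2$, this idea goes back to~\cite{KK}.) We choose a local random matching of pieces and contract its members. The edges of $\cH$ made up of contracted pieces form a hypergraph of small codegree, which the Pippenger--Spencer theorem colours efficiently. Finally, as in~\cite{KahnMulti}, locality lets us apply the Local Lemma. It shows that $\cH$ can be divided evenly among about $\sqrt D$ such hypergraphs.

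\section{Tools}

\subsection{Probabilistic tools}

We use the following standard results (see e.g.~\cite{AS,Hoeffding}).

\begin{lemma}[Hoeffding and Chernoff bounds]\label{lem:conc}
Let $X$ be a sum of $n$ independent random variables with values in $[0,B]$.
\begin{enumerate}[label=\upshape(\roman*)]
\item For $a>0$, we have $\PP[X\le\EE X-a]\le\exp(-2a^2/(nB^2))$.
\item If $B=1$, $\EE X\le m$, and $\gamma\in(0,1)$, then $\PP[X\ge(1+\gamma)m]\le\exp(-\gamma^2m/3)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Local Lemma]\label{lem:LLL}
Consider finitely many events, each of which has probability at most $q$ and is mutually independent of all but at most $m$ of the others. If $\mathrm eq(m+1)\le1$, then with positive probability none of them occurs.
\end{lemma}

\subsection{Colouring hypergraphs of small codegree}

We use the Pippenger--Spencer theorem in the following form, which is contained in Kahn's theorem.

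\begin{theorem}[\cite{PS,KahnList}]\label{thm:PS}
Let $1/D\ll\xi\ll\gamma,1/k$. If $\cH$ is a $k$-bounded hypergraph with $\Delta(\cH)\le D$ and $\Delta_2(\cH)\le\xi D$, then $\chi'(\cH)\le(1+\gamma)D$.
\end{theorem}

Repeated edges cause no difficulty here, since one can add a new vertex to every edge and replace $k$ by $k+1$.

\subsection{A fixed point lemma}

\begin{lemma}\label{lem:fixed}
Let $E$ be a finite set, let $K>1$ and $\theta>0$, and let $g\colon\mathbb R^E\to[0,\infty)^E$ be continuous. Suppose that
\[
\sum_{p\in E}K^{\lambda_p}g_p(\lambda)\le\frac\theta2\sum_{p\in E}K^{\lambda_p}\qquad\text{for all }\lambda\in\mathbb R^E .
\]
Then there exists $\lambda\in\mathbb R^E$ with $g_p(\lambda)\le\theta$ for all $p\in E$.
\end{lemma}

\begin{proof}
Choose $\Lambda>0$ with $K^\Lambda>2|E|$. Consider the continuous map from $[0,\Lambda]^E$ to itself whose $p$th coordinate is the point of $[0,\Lambda]$ nearest to $\lambda_p+g_p(\lambda)-\theta$. By Brouwer's theorem it has a fixed point $\lambda$. Then $g_p(\lambda)\ge\theta$ whenever $\lambda_p>0$, and $g_p(\lambda)\le\theta$ whenever $\lambda_p<\Lambda$.

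Let $W\coloneqq\sum_pK^{\lambda_p}$. The coordinates with $\lambda_p=0$ contribute at most $|E|$ to $W$, so the hypothesis gives $\theta(W-|E|)\le\theta W/2$. Hence $W\le2|E|<K^\Lambda$, and so $\lambda_p<\Lambda$ for all $p$.
\end{proof}

\section{Vortices and local random matchings}\label{sec:vortex}

In this section we prove Theorem~\ref{thm:local}. Throughout, $\cP$ is a $t$-bounded hypergraph with $\Delta(\cP)\le d$, and $x$ is a fractional matching of $\cP$. Every edge meets at most $td$ edges, including itself, so we may fix a proper edge-colouring $c\colon\cP\to[td]$. None of the constants below depends on $\cP$ or $x$.

\subsection{Local procedures}

We will need to run the same construction on many subsets of $\cP$, so we describe it in the following terms.

\begin{definition}[Procedure]
An \emph{$R$-round procedure} takes a set $F\subseteq\cP$ as input. The initial state of an edge $p\in F$ consists of its name and a random seed. The seeds are independent, and their distributions do not depend on $F$. In each of $R$ rounds, every $p\in F$ replaces its state by a function of the states of the edges of $F$ that meet $p$. These functions may depend on $\cP$, $x$, and $c$, but not on $F$. The output at $p$ is read off from its final state.
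\end{definition}

Suppose that an $R$-round procedure outputs a matching $M(F)\subseteq F$. The following two properties are immediate.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If $F'$ is a union of components of $F$, then $M(F)\cap F'$ has the same distribution as $M(F')$.
\item\label{P2} Let $(u_q)_{q\in\cP}$ be independent of each other and of the seeds. Let $F$ be a random set such that each event $\{p\in F\}$ is determined by those $u_q$ for which $q$ meets $p$. Then $M(F)$ is $(R+1)$-local in $\cP$.
\end{enumerate}
For \ref{P2}, include $u_q$ and the seed of $q$ in the label of one vertex of $q$.

\subsection{Vortices}

\begin{definition}[Vortex]\label{def:vortex}
A \emph{vortex} in $F\subseteq\cP$ is a sequence $(Z_1,\dots,Z_J)$ of disjoint subsets of $F$ with the following property. For all $j\in[J]$, every $p\in Z_j$ has a vertex which lies in at most $t$ edges of $Z_j$ and in no edge of $Z_{j+1}\cup\dots\cup Z_J$. A \emph{$Q$-weighting} of the vortex is a function $m\colon F\to\mathbb Z_{\ge0}$ which vanishes outside $Z_1\cup\dots\cup Z_J$ and satisfies $\sum_{p\ni v}m_p\le Q$ for every vertex $v$.
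\end{definition}

The next lemma provides a random vortex which, in expectation, carries almost all of $x$.

\begin{lemma}[Vortex existence lemma]\label{lem:vortex}
For all $t,d\in\mathbb N$ and $\gamma\in(0,1)$ with $1/\gamma\in\mathbb N$, there exist $J,R\in\mathbb N$ such that the following holds. There is an $R$-round procedure which, for every $F\subseteq\cP$, outputs a vortex $(Z_1,\dots,Z_J)$ in $F$ and a $(1/\gamma+1)$-weighting $m$ of it such that
\[
\sum_{p\in F}\big(x_p-\gamma\,\EE m_p\big)_+\le7\gamma|F| .
\]
\end{lemma}

\begin{proof}
Let
\[
r\coloneqq\big\lceil10t(t+1)d^2/\gamma^3\big\rceil,\qquad h\coloneqq2^{-r}\gamma,\qquad J\coloneqq\big\lceil10(t+1)/(\gamma h^2)\big\rceil .
\]
Let $\sigma^j_p$, for $j\in[J]$ and $p\in F$, be independent uniformly random signs. We start with $y^0\coloneqq x|_F$ and the set $A_1\coloneqq\{p\in F:x_p\ge\gamma\}$ of \emph{live} edges. For $j=1,\dots,J$ we do the following.
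\begin{itemize}
\item Let $Z_j$ be the set of edges of $A_j$ having a vertex which lies in at most $t$ edges of $A_j$. Let $A_j'\coloneqq A_j\setminus Z_j$.
\item Let $B_j$ be the vertex--edge incidence matrix of $A'_j$, with columns indexed by $A_j'$, and let
\[
N_j\coloneqq\Big(I-\frac{B_j^{\mathsf T}B_j}{td}\Big)^r .
\]
Put $y^j\coloneqq y^{j-1}+hN_j\sigma^j$ on $A_j'$, where $\sigma^j=(\sigma^j_p)_{p\in A'_j}$. Put $y^j\coloneqq y^{j-1}$ on $F\setminus A_j'$.
\item Let $A_{j+1}\coloneqq\{p\in A_j':\gamma\le y^j_p\le2\}$.
\end{itemize}
If a vertex lies in at most $t$ edges of $A_j$, then all of these belong to $Z_j$. Hence $(Z_1,\dots,Z_J)$ is a vortex.

The matrix $B_j^{\mathsf T}B_j$ is positive semidefinite, has non-negative entries, and has row sums at most $td$. So its eigenvalues lie in $[0,td]$, and the absolute row sums of $N_j$ are at most $2^r$. Therefore each coordinate of $y^j$ changes by at most $\gamma$ in one step. Only coordinates with values in $[\gamma,2]$ are changed, so $y^j\in[0,3]^F$ for all $j$. Moreover, $A_j'$ and $N_j$ are determined by the signs used before step $j$. Hence $(y^j)$ is a martingale, and in particular $\EE y^J_p=x_p$.

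We first show that few edges stay live. Every vertex covered by $A_j'$ lies in at least $t+1$ edges of $A_j$. So $B_j$ has at most $t|A_j|/(t+1)$ non-zero rows. Since $N_j$ is symmetric and acts as the identity on $\ker B_j$, we have
\[
\tr(N_j^2)\ge\dim\ker B_j\ge\frac{|A_j|}{t+1}-|Z_j| .
\]
Martingale increments are orthogonal and $\sum_j|Z_j|\le|F|$, so
\[
9|F|\ge\EE\|y^J-y^0\|^2=h^2\sum_{j=1}^J\EE\tr(N_j^2)\ge\frac{h^2}{t+1}\sum_{j=1}^J\EE|A_j|-h^2|F| .
\]
Thus
\begin{equation}\label{eq:live}
h^2\sum_{j=1}^J\EE|A_j|\le10(t+1)|F| .
\end{equation}
The sets $A_j$ are decreasing, so our choice of $J$ gives $\EE|A_{J+1}|\le\gamma|F|$.

Next we show that the total weights at the vertices change little. For $a\in[0,td]$ we have $a(1-a/(td))^{2r}\le a\mathrm e^{-2ra/(td)}\le td/r$. Hence $\tr(N_jB_j^{\mathsf T}B_jN_j)\le td|A_j|/r$. Let $B$ be the incidence matrix of $F$. By orthogonality and~\eqref{eq:live},
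\[
\EE\|B(y^J-y^0)\|^2=h^2\sum_{j=1}^J\EE\tr(N_jB_j^{\mathsf T}B_jN_j)\le\frac{10t(t+1)d}{r}|F|\le\frac{\gamma^3}{d}|F| .
\]
Call a vertex $v$ \emph{full} if $(By^J)_v>1+\gamma$. Since $(By^0)_v\le1$ for all $v$, the expected number of full vertices is at most $\gamma|F|/d$. Call $p\in F$ \emph{lost} if $p\in A_{J+1}$ or $p$ contains a full vertex. The expected number of lost edges is at most $2\gamma|F|$.

Let $m_p\coloneqq\lfloor y^J_p/\gamma\rfloor$ if $p\in Z_1\cup\dots\cup Z_J$ and $p$ is not lost, and let $m_p\coloneqq0$ otherwise. This is a $(1/\gamma+1)$-weighting. Suppose that $p$ is neither lost nor in the vortex. Then $y^J_p\notin[\gamma,2]$. As $p$ contains no full vertex, this means that $y^J_p<\gamma$. So for every $p\in F$ we have
\[
\gamma m_p\ge y^J_p-\gamma-3\cdot\one[p\text{ is lost}] .
\]
Taking expectations gives $(x_p-\gamma\,\EE m_p)_+\le\gamma+3\,\PP[p\text{ is lost}]$. Summing over $p$ gives the required bound.

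Finally, multiplication by $N_j$ can be carried out in $r$ rounds. Each step therefore takes at most $r+2$ rounds, and one further round suffices to determine $m$.
\end{proof}

\subsection{Matchings from a vortex}

We now colour the levels of the vortex in reverse order and keep one colour class.

\begin{lemma}\label{lem:average}
For all $t,d\in\mathbb N$ and $\beta>0$, there exists $R\in\mathbb N$ such that the following holds. There is an $R$-round procedure which, for every $F\subseteq\cP$, outputs a matching $M(F)\subseteq F$ such that
\[
\sum_{p\in F}\Big(\frac{x_p}{\rho_t}-\PP[p\in M(F)]\Big)_+\le\beta|F| .
\]
\end{lemma}

\begin{proof}
Choose $\gamma\le\min\{\beta/8,1/2\}$ with $1/\gamma\in\mathbb N$, and let $Q\coloneqq1/\gamma+1$. Run the procedure of Lemma~\ref{lem:vortex} to obtain $(Z_1,\dots,Z_J)$ and $m$. Give each $p\in Z_j$ the \emph{rank} $(-j,m_p,c(p))$, and order the ranks lexicographically. There are at most $J(Q+1)td$ ranks, and the edges of any one rank are pairwise disjoint.

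Fix $p\in Z_j$. Let $\Sigma_p$ be the sum of $m_q$ over all edges $q$ which meet $p$ and have smaller rank. We claim that
\begin{equation}\label{eq:greedy}
m_p+\Sigma_p\le\rho_tQ .
\end{equation}
Let $v\in p$ be the vertex given by Definition~\ref{def:vortex}. The edges $q\ni v$ of smaller rank belong to $Z_j$ and satisfy $m_q\le m_p$, and there are at most $t-1$ of them. So they contribute at most $\min\{(t-1)m_p,\,Q-m_p\}$ to $\Sigma_p$. The edges through any other vertex of $p$ contribute at most $Q-m_p$. Hence
\[
m_p+\Sigma_p\le\min\big\{(t-1)Q+m_p,\;tQ-(t-1)m_p\big\} .
\]
The first expression is at most $\rho_tQ$ if $m_p\le Q/t$, and the second is at most $\rho_tQ$ if $m_p\ge Q/t$. This proves~\eqref{eq:greedy}.

Let $N\coloneqq\lfloor\rho_tQ\rfloor$. We process the ranks in increasing order, using one round for each. When its rank is processed, $p$ chooses a uniformly random set of $m_p$ colours from those colours in $[N]$ which have not been chosen by an edge meeting $p$. This is possible by~\eqref{eq:greedy}. Let $M(F)$ be the set of edges which chose colour $1$. Then $M(F)$ is a matching.

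Conditional on the vortex and $m$, the colouring is invariant in distribution under permutations of $[N]$. Therefore
\[
\PP[p\in M(F)]=\frac{\EE m_p}{N}\ge\frac{\gamma\,\EE m_p}{(1+\gamma)\rho_t} .
\]
Since $x_p\le1\le\rho_t$, it follows that $x_p/\rho_t-\PP[p\in M(F)]\le(x_p-\gamma\,\EE m_p)_++\gamma$. By Lemma~\ref{lem:vortex}, the sum in the statement is at most $8\gamma|F|\le\beta|F|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

It remains to pass from an average edge to every edge. We apply Lemma~\ref{lem:average} to a random subset of $\cP$ in which edges of very different weights lie in different components.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let
\[
\theta\coloneqq\delta^2,\qquad S\coloneqq\lceil12/\theta\rceil,\qquad K\coloneqq6td/\theta,\qquad\beta\coloneqq\theta/(6K^{S+1}),
\]
and take the procedure given by Lemma~\ref{lem:average} for this $\beta$. For $F\subseteq\cP$ and $p\in\cP$, let
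\[
\varphi(F,p)\coloneqq
\begin{cases}
\big(x_p/\rho_t-\PP[p\in M(F)]\big)_+&\text{if }p\in F,\\
1&\text{if }p\notin F.
\end{cases}
\]
Then $0\le\varphi\le1$ and $\PP[p\in M(F)]\ge x_p/\rho_t-\varphi(F,p)$. By \ref{P1} and Lemma~\ref{lem:average}, if $F'$ is a union of components of $F$, then
\begin{equation}\label{eq:components}
\sum_{p\in F'}\varphi(F,p)\le\beta|F'| .
\end{equation}

Let $(u_p)_{p\in\cP}$ be independent and uniform on $[0,1)$. For $\lambda\in\mathbb R^{\cP}$ and $s\in[S]$, define
\[
b_s(p)\coloneqq\Big\lfloor\frac{\lambda_p+u_p+s}{S}\Big\rfloor,\qquad F_s\coloneqq\{p\in\cP:b_s(q)\le b_s(p)\text{ for all $q$ meeting }p\},
\]
and let
\[
g_p(\lambda)\coloneqq\frac1S\sum_{s\in[S]}\EE\,\varphi(F_s,p) .
\]
For fixed $s$, the variables $b_s(p)$ are independent and their distributions depend continuously on $\lambda$. Hence $g$ is continuous.

We now verify the hypothesis of Lemma~\ref{lem:fixed}. Fix $\lambda$, and let $w_p\coloneqq K^{\lambda_p}$ and $W\coloneqq\sum_pw_p$. We split the sum $\sum_pw_pg_p(\lambda)$ into three parts.

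First, call $p$ \emph{dominated} if it meets an edge $q$ with $\lambda_q\ge\lambda_p+1$. Then $w_p\le w_q/K$, and each $q$ meets at most $td$ edges. So the dominated edges contribute at most $tdW/K=\theta W/6$.

Second, suppose that $p$ is not dominated and $p\notin F_s$. Every $q$ meeting $p$ satisfies $\lambda_q+u_q<\lambda_p+u_p+2$. So the open interval $(\lambda_p+u_p+s,\,\lambda_p+u_p+s+2)$ contains a multiple of $S$. For a given $u_p$, this happens for at most two values of $s\in[S]$. These terms therefore contribute at most $2W/S\le\theta W/6$.

Third, consider the terms with $p\in F_s$. Two edges of $F_s$ which meet have the same value of $b_s$. Hence, for each integer $b$, the set $F'\coloneqq\{p\in F_s:b_s(p)=b\}$ is a union of components of $F_s$. The weights of any two edges in $F'$ differ by a factor of at most $K^{S+1}$. So by~\eqref{eq:components},
\[
\sum_{p\in F'}w_p\,\varphi(F_s,p)\le K^{S+1}\beta\sum_{p\in F'}w_p=\frac\theta6\sum_{p\in F'}w_p .
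\]
Summing over $b$, we see that these terms contribute at most $\theta W/6$.

Altogether $\sum_pw_pg_p(\lambda)\le\theta W/2$. By Lemma~\ref{lem:fixed}, we can fix $\lambda$ with $g_p(\lambda)\le\delta^2$ for all $p$. Let $M_s\coloneqq M(F_s)$, where the seeds are independent of $(u_p)$. By \ref{P2}, each $M_s$ is $R$-local for some $R$ depending only on $t$, $d$, and $\delta$. Moreover,
\[
\PP[p\in M_s]\ge x_p/\rho_t-\EE\,\varphi(F_s,p) .
\]
Since $g_p(\lambda)\le\delta^2$, we have $\EE\,\varphi(F_s,p)>\delta$ for at most $\delta S$ indices $s$.
\end{proof}

\section{Packets}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}, subject to Lemma~\ref{lem:packets} below, whose proof is given in Section~\ref{sec:packets}. The following definition describes a weighted subhypergraph which has small codegree once certain vertex sets are contracted.

\begin{definition}[Packet]
An \emph{$(a,b)$-packet} in a hypergraph $\cH$ is a pair $(\cQ,z)$, where $\cQ$ is a family of pairwise disjoint non-empty vertex sets, called \emph{blocks}, and $z\colon\cH\to[0,\infty)$ satisfies the following.
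\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} Every edge $e$ with $z_e>0$ is a union of blocks.
\item\label{Q2} $\sum_{e\supseteq q}z_e\le a$ for every block $q$.
\item\label{Q3} $\sum_{e\supseteq q\cup q'}z_e\le b$ for all distinct blocks $q$ and $q'$.
\end{enumerate}
\end{definition}

Given $D$ and $0<\eta'<\eta$, we call an edge of $\cH$ \emph{$(\eta',\eta)$-separated} if it contains no pair of vertices whose degree lies in $(\eta'D,\eta D]$.

\begin{lemma}\label{lem:packets}
For all integers $k\ge t\ge1$, all $0<\gamma\le1/(4k)$, and all $\xi,\eta\in(0,1)$, there exist $\eta'\in(0,\eta)$ and $B,R,S\in\mathbb N$ such that the following holds for all $D\ge1$. Let $\cH$ be a $k$-bounded hypergraph with $\Delta(\cH)\le D$ and $\Delta_{t+1}(\cH)\le\eta'D$. Then there are random $((\rho_t+8k^2\gamma)D,\,\xi D)$-packets $(\cQ^s,z^s)$ in $\cH$, for $s\in[S]$, such that
\begin{enumerate}[label=\upshape(\roman*)]
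\item each $z^s$ is $R$-local in $\cH$ and takes values in $[0,B]$, and
\item $\frac1S\sum_{s\in[S]}\EE z^s_e\ge1-2\gamma$ for every $(\eta',\eta)$-separated edge $e$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\xi\ll\gamma\ll\eps,1/k$, and let $I\coloneqq\lceil k^2/\gamma\rceil$ and $\eta_0\coloneqq1/2$. For $i=1,\dots,I$ in turn, apply Lemma~\ref{lem:packets} with $\eta_{i-1}$ in place of $\eta$, and let $\eta_i,B_i,R_i,S_i$ be the resulting constants. Let $\delta\coloneqq\eta_I$, $B\coloneqq\max_iB_i$, and $R\coloneqq\max_iR_i$. Let $D$ be sufficiently large in terms of all these constants, and let $\cH$ be as in the statement.

Since $\delta\le\eta_i$, the conclusion of Lemma~\ref{lem:packets} holds for $\cH$ and each $i\in[I]$. The intervals $(\eta_iD,\eta_{i-1}D]$ are disjoint, and an edge contains fewer than $k^2$ pairs. So every edge is $(\eta_i,\eta_{i-1})$-separated for at least $(1-\gamma)I$ indices $i$.

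Choose a multiple $T$ of $IS_1\cdots S_I$ with $\sqrt D\le T\le2\sqrt D$. For all $i\in[I]$ and $s\in[S_i]$, take $T/(IS_i)$ copies of the $s$th random packet obtained for $i$, with all copies independent. Denote the resulting packets by $(\cQ^j,z^j)$ for $j\in[T]$, and let $W_e\coloneqq\sum_{j\in[T]}z^j_e$. For every edge $e$,
\[
\EE W_e\ge(1-\gamma)(1-2\gamma)T\ge(1-3\gamma)T .
\]
By Lemma~\ref{lem:conc}(i), the event that $W_e<(1-4\gamma)T$ has probability at most $\exp(-2\gamma^2T/B^2)$. It is determined by the labels at distance at most $R$ from $e$. It is therefore mutually independent of the corresponding events for all edges at distance greater than $2R$ from $e$, and there are at most $(kD)^{2R+1}$ other edges. By Lemma~\ref{lem:LLL}, we can fix an outcome in which
\[
W_e\ge(1-4\gamma)T\qquad\text{for all }e\in\cH .
\]

Now assign each edge $e$ independently to an index $j\in[T]$, choosing $j$ with probability $z^j_e/W_e$. Let $\cH_j$ be the $k$-bounded hypergraph with vertex set $\cQ^j$ which has, for each $e$ assigned to $j$, an edge consisting of the blocks contained in $e$. By \ref{Q1}, two edges assigned to $j$ intersect if and only if the corresponding edges of $\cH_j$ intersect. Hence $\chi'(\cH)\le\sum_{j}\chi'(\cH_j)$. Let
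\[
D'\coloneqq\frac{(\rho_t+8k^2\gamma)D}{(1-4\gamma)T}\ge\frac{\sqrt D}{2} .
\]
By \ref{Q2} and \ref{Q3}, the expected degree in $\cH_j$ of a block is at most $D'$, and that of a pair of blocks is at most $\xi D'$.

For each $j$, and each block or pair of blocks of $\cQ^j$ contained in some edge of $\cH$, consider the event that its degree in $\cH_j$ exceeds $(1+\gamma)D'$ or $(1+\gamma)\xi D'$, respectively. By Lemma~\ref{lem:conc}(ii), each such event has probability at most $\exp(-\gamma^2\xi D'/3)$. Each event is determined by the assignments of at most $D$ edges, and each edge is involved in at most $k^2T$ events. By Lemma~\ref{lem:LLL}, there is an assignment for which
\[
\Delta(\cH_j)\le(1+\gamma)D'\quad\text{and}\quad\Delta_2(\cH_j)\le\xi(1+\gamma)D'\qquad\text{for all }j\in[T] .
\]
Theorem~\ref{thm:PS} now gives $\chi'(\cH_j)\le(1+\gamma)^2D'$ for all $j$. Therefore
\[
\chi'(\cH)\le\frac{(1+\gamma)^2(\rho_t+8k^2\gamma)}{1-4\gamma}D\le(\rho_t+\eps)D,
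\]
as required.
\end{proof}

\section{Proof of Lemma~\ref{lem:packets}}\label{sec:packets}

We first describe the construction informally. Most blocks will be members of a local random matching in the reduced hypergraph. An edge of $\cH$ receives positive weight if all its pieces are selected, and its weight is the reciprocal of the probability of this event. This does not work for pieces which are too large or too close to another piece of the same edge. Each vertex lies in few such pieces, so we can deal with them using a small random reserve of single vertices. Finally, a second moment calculation shows that few blocks receive too much weight.

\begin{proof}[Proof of Lemma~\ref{lem:packets}]
Write $\rho\coloneqq\rho_t$, and note that $1\le\rho\le k$.

\medskip\noindent\textbf{The reduced hypergraph.}
Let $\Gamma$ be the graph on $V(\cH)$ whose edges are the pairs of degree greater than $\eta D$ in $\cH$. Then $\Delta(\Gamma)\le k/\eta$. The \emph{pieces} of an edge $e\in\cH$ are the vertex sets of the components of $\Gamma[e]$.

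Let $\cP$ be the hypergraph on $V(\cH)$ whose edges are the non-empty sets of size at most $t$ which induce connected subgraphs of $\Gamma$, each taken once. Then $\Delta(\cP)\le d$ for some $d\in\mathbb N$ depending only on $k$ and $\eta$. For $p\in\cP$, let $\mu(p)$ be the number of edges of $\cH$ which have $p$ as a piece, and let
\[
x_p\coloneqq\frac{\mu(p)/D+\gamma/d}{1+\gamma}\ge\frac{\gamma}{2d} .
\]
Since $\sum_{p\ni v}\mu(p)\le D$ for every vertex $v$, this is a fractional matching of $\cP$.

Apply Theorem~\ref{thm:local} with $\gamma^2/(2dk)$ in place of $\delta$. We obtain $R_0,S\in\mathbb N$ and $R_0$-local random matchings $M_1,\dots,M_S$ of $\cP$. Let
\[
L\coloneqq tR_0,\qquad R\coloneqq L+1,\qquad b\coloneqq(k/\eta+1)^{2L+k},\qquad B\coloneqq\lceil4dk/\gamma\rceil^k,\qquad\eta'\coloneqq\frac{\eta\xi\gamma^3}{2k^2B^2b^k} .
\]
None of these constants depends on $\cH$ or $D$. There are at most $b$ vertices within distance $2L+k$ of any given vertex in $\Gamma$. We call two vertex sets \emph{far apart} if their distance in $\Gamma$ is greater than $2L$. From now on, `separated' means `$(\eta',\eta)$-separated'. By the definition of the pieces,
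\begin{equation}\label{eq:light}
\text{if $u$ and $v$ lie in different pieces of a separated edge, then }d_\cH(\{u,v\})\le\eta'D .
\end{equation}

Call $p\in\cP$ \emph{$s$-fair} if $\PP[p\in M_s]\ge(1-\gamma)x_p/\rho$. Call $e\in\cH$ \emph{$s$-eligible} if it is separated and all its pieces of size at most $t$ are $s$-fair. We have $\gamma^2/(2dk)\le\gamma x_p/\rho$ for all $p$, and an edge has at most $k$ pieces. So by Theorem~\ref{thm:local}, every separated edge is $s$-eligible for at least $(1-\gamma)S$ indices $s$.

It therefore suffices to construct, for each fixed $s\in[S]$, a random packet $(\cQ,z)$ with the stated parameters which satisfies (i) and
\begin{equation}\label{eq:goal}
\EE z_e\ge1-\gamma\qquad\text{for every $s$-eligible edge }e .
\end{equation}
We fix $s$ and simply write `fair' and `eligible'.

\medskip\noindent\textbf{The blocks.}
Let $U\subseteq V(\cH)$ contain each vertex with probability $\gamma$, independently of the other vertices and of $M_s$. We add the indicator of $v\in U$ to the label of $v$. Call $p\in\cP$ \emph{active} if $p\in M_s$ and $p\cap U=\varnothing$. This event is determined by the labels within distance $L$ of $p$ in $\Gamma$. Let $\pi_p$ be its probability.

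If $p$ is fair, then $\pi_p\ge(1-\gamma)^{k+1}x_p/\rho\ge(1-2k\gamma)x_p/\rho$. As $\gamma\le1/(4k)$, this gives
\begin{equation}\label{eq:pi}
\pi_p\ge\frac{\gamma}{4dk}\qquad\text{and}\qquad\frac{\mu(p)}{\pi_p}\le\frac{(1+\gamma)\rho D}{1-2k\gamma}\le(\rho+6k^2\gamma)D .
\end{equation}
Let $\cQ$ consist of all active sets together with the singletons $\{v\}$ for $v\in U$. These blocks are pairwise disjoint.

\medskip\noindent\textbf{The weights.}
Let $e$ be an eligible edge. A piece $p$ of $e$ is \emph{typical} if $|p|\le t$ and $p$ and $e\setminus p$ are far apart. Let $e^\circ$ be the union of the remaining pieces of $e$, and define
\[
\widetilde z_e\coloneqq\prod_{p\text{ typical piece of }e}\frac{\one[p\text{ is active}]}{\pi_p}\;\prod_{v\in e^\circ}\frac{\one[v\in U]}{\gamma} .
\]
The factors have mean $1$ and are determined by pairwise disjoint sets of labels. Hence $\EE\widetilde z_e=1$. By~\eqref{eq:pi}, we have $\widetilde z_e\le B$. For all edges which are not eligible, let $\widetilde z_e\coloneqq0$.

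If $\widetilde z_e>0$, then $e$ is a union of blocks, and these blocks are exactly the typical pieces of $e$ and the singletons in $e^\circ$. For $p\in\cP$, let $\cF_p$ be the set of eligible edges which have $p$ as a typical piece. Call $p$ \emph{overloaded} if
\[
\sum_{f\in\cF_p}\widetilde z_f>(\rho+8k^2\gamma)D .
\]
Let $z_e\coloneqq0$ if $e$ is eligible and has an overloaded typical piece, and let $z_e\coloneqq\widetilde z_e$ otherwise.

The value $z_e$ is determined by the values $\widetilde z_f$ for the edges $f$ meeting $e$. Distances in $\cH$ are at most those in $\Gamma$, so $z$ is $(L+1)$-local in $\cH$. Thus (i) holds.

\begin{claim}
$(\cQ,z)$ is a $((\rho+8k^2\gamma)D,\,\xi D)$-packet.
\end{claim}

\begin{proof}[Proof of claim]
We have already checked \ref{Q1}. Property \ref{Q2} holds for active blocks by the definition of $z$. Let $q$ and $q'$ be distinct active blocks. They are different pieces of every edge $e\supseteq q\cup q'$ with $z_e>0$. By~\eqref{eq:light}, there are at most $\eta'D$ such edges, and their total weight is at most $B\eta'D\le\xi D$.

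It remains to show that $\sum_{e\ni v}z_e\le\xi D$ for every $v\in U$, since this gives \ref{Q2} and \ref{Q3} in all cases involving the block $\{v\}$. If $v\in e$ and $z_e>0$, then $v\in e^\circ$. Let $p$ be the piece of $e$ containing $v$. There are two cases.
\begin{itemize}
\item If $|p|>t$, then $e$ contains a set of $t+1$ vertices which includes $v$ and induces a connected subgraph of $\Gamma$. There are at most $b^t$ such sets, and each lies in at most $\Delta_{t+1}(\cH)\le\eta'D$ edges.
\item If $|p|\le t$, then some $u\in e\setminus p$ is within distance $2L+k$ of $v$ in $\Gamma$. There are at most $b$ choices for $u$, and by~\eqref{eq:light} each accounts for at most $\eta'D$ edges.
\end{itemize}
Hence $\sum_{e\ni v}z_e\le2b^kB\eta'D\le\xi D$.
\end{proof}

\begin{claim}\label{claim:overload}
If $p$ is a typical piece of an eligible edge $e$, then $\PP[p\text{ is overloaded}\mid\widetilde z_e>0]\le\gamma/k$.
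\end{claim}

\begin{proof}[Proof of claim]
Note that $|\cF_p|\le\mu(p)\le D$. For $f\in\cF_p$, write $\widetilde z_f=\one[p\text{ is active}]\cdot Y_f$, where $Y_f$ is $1/\pi_p$ times the product of the remaining factors in the definition of $\widetilde z_f$. Then $0\le Y_f\le B$ and $\EE Y_f=1/\pi_p$. Moreover, $Y_f$ is determined by the labels within distance $L$ of $f\setminus p$ in $\Gamma$.

By~\eqref{eq:light}, every vertex outside $p$ lies in at most $\eta'D$ edges of $\cF_p$. So for every set $X$ of at most $k$ vertices,
\begin{equation}\label{eq:near}
\big|\{f\in\cF_p:\text{$f\setminus p$ and $X$ are not far apart}\}\big|\le kb\eta'D .
\end{equation}
Let $\cF'$ be the set of $f\in\cF_p$ for which $f\setminus p$ and $e$ are far apart, and let $Y\coloneqq\sum_{f\in\cF'}Y_f$. By~\eqref{eq:near} with $X=e$,
\[
\sum_{f\in\cF_p}\widetilde z_f\le Y+kbB\eta'D\le Y+\gamma D .
\]
By~\eqref{eq:pi}, we have $\EE Y\le(\rho+6k^2\gamma)D$. So if $p$ is overloaded, then $Y>\EE Y+\gamma D$.

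The variables $Y_f$ and $Y_{f'}$ are independent whenever $f\setminus p$ and $f'\setminus p$ are far apart. Thus~\eqref{eq:near} gives $\Var Y\le kbB^2\eta'D^2$. Finally, $\widetilde z_e$ is determined by the labels within distance $L$ of $e$ in $\Gamma$, so it is independent of $Y$. By Chebyshev's inequality,
\[
\PP[p\text{ is overloaded}\mid\widetilde z_e>0]\le\PP[Y>\EE Y+\gamma D]\le\frac{kbB^2\eta'}{\gamma^2}\le\frac\gamma k,
\]
as claimed.
\end{proof}

An eligible edge $e$ has at most $k$ typical pieces, and $\widetilde z_e$ takes only one non-zero value. So Claim~\ref{claim:overload} implies that $\EE z_e\ge(1-\gamma)\EE\widetilde z_e=1-\gamma$. This is~\eqref{eq:goal}, and the lemma follows.
\end{proof}

\end{document}
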